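\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\LW}{\mathrm{CH}_0^{\mathrm{LW}}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\DB}{\underline{\Omega}}

\begin{document}

\title{Zero-cycles on singular complex varieties via logarithmic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer a question of Binda and Krishna over $\CC$. The Levine--Weibel Chow group of zero-cycles of a projective variety equals its homotopy invariant motivic cohomology if and only if all its regular differential forms have logarithmic poles. This applies to every variety with Du Bois singularities. Using the minimal model program, we deduce that the Levine--Weibel Chow group of a quasi-projective variety of klt type is the Chow group of a resolution, integrally and in every dimension.

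\begin{center}{\bf Résumé}\end{center}
{\bf Zéro-cycles sur les variétés complexes singulières et formes logarithmiques.} Le groupe de Chow de Levine--Weibel d'une variété projective complexe coïncide avec sa cohomologie motivique invariante par homotopie si et seulement si toutes ses formes régulières sont à pôles logarithmiques. Pour une variété quasi-projective de type klt, il coïncide avec le groupe de Chow d'une désingularisation.
\end{abstract}

\section*{Version française abrégée}
Soit $X$ une variété projective complexe réduite, de dimension pure $d$. Binda et Krishna ont demandé pour quelles singularités l'application cycle $\LW(X)\to H^{2d}(X,\ZZ(d))$ est bijective. Le théorème \ref{main} dit que c'est le cas exactement lorsque les formes régulières sur $X$ sont à pôles logarithmiques sur une désingularisation. La nécessité résulte d'un calcul de résidus. Pour la suffisance, on exprime la fibre de $K\to KH$ au moyen de complexes de de Rham tronqués, et la théorie de Hodge ramène le problème à la cohomologie cohérente en degré $d$.

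Lorsque $X$ est de type klt, on suit ensuite le groupe $H^{2d}(-,\QQ(d))$ le long d'un programme des modèles minimaux issu d'une désingularisation $Y$. On obtient $\LW(X)\cong\CH_0(Y)$ (théorème \ref{klt}), d'où un critère de scindage pour les modules projectifs (corollaire \ref{cor}).

\section{Introduction and statement of the main results}
M.~Levine and C.~Weibel \cite{LW} attached to a singular variety $X$ of dimension $d$ a group $\LW(X)$, generated by the smooth points of $X$ with relations coming from Cartier curves. This group, rather than Fulton's $\CH_0(X)$, controls the splitting of vector bundles on affine varieties, but it is hard to compute. There is a cycle map \cite{KP}
\[\lambda_X:\LW(X)\longrightarrow H^{2d}(X,\ZZ(d))\]
to the homotopy invariant motivic cohomology of Friedlander--Voevodsky. In \cite[\S1.4]{BK}, F.~Binda and A.~Krishna asked for which singularities $\lambda_X$ is an isomorphism, and they obtained positive results for normal crossing varieties (see also \cite{BK2}). We give a complete answer for projective varieties over $\CC$.

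All varieties will be complex. Let $X$ be reduced and of pure dimension $d\ge1$, with singular locus $Z$ and smooth locus $U$. Let $\pi:Y\to X$ be a projective resolution which is an isomorphism over $U$, such that $E=Y\setminus U$ is a simple normal crossing divisor. The sheaf of \emph{regular $p$-forms} is $\omega_X^p=\mathcal{H}om(\Omega_X^{d-p},\omega_X)$, where $\omega_X$ is the dualizing sheaf. Its sections are determined by their restrictions to $U$, which are $p$-forms. If $X$ is normal, then $H^0(X,\omega_X^p)=H^0(U,\Omega_U^p)$.

\begin{theorem}\label{main}
For $X$ reduced, projective and of pure dimension $d$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\lambda_X$ is an isomorphism.
\item[(ii)] $H^0(X,\omega_X^p)\subseteq H^0(Y,\Omega_Y^p(\log E))$ for $p=0,\dots,d$.
\item[(iii)] $H^d(X,\Omega_X^j)\to H^d_\cdh(X,\Omega^j)$ is an isomorphism for $j=0,\dots,d$.
\end{enumerate}
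These conditions hold if $X$ has Du Bois singularities.
\end{theorem}

An older problem is to compare $\LW(X)$ with $\CH_0(Y)$. Krishna and V.~Srinivas \cite{KS} proved that they agree for surfaces with rational singularities, and this is also known for isolated quotient singularities \cite{PS}. Recall that a normal variety $X$ is of \emph{klt type} if $(X,\Delta)$ is klt for some effective $\QQ$-divisor $\Delta$.

\begin{theorem}\label{klt}
If $X$ is a quasi-projective variety of klt type, then the natural maps
\[\LW(X)\longrightarrow\CH_0(Y)\longrightarrow\CH_0(X)\]
are isomorphisms.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be of klt type and of dimension $d\ge2$.
\begin{enumerate}
\item[(a)] If $X$ is projective and rationally connected, for instance a klt Fano variety, then $\LW(X)=\ZZ$.
\item[(b)] Let $X=\operatorname{Spec}A$. A projective $A$-module $P$ of rank $d$ has a free summand of rank one if and only if $c_d(P)\cap[X]=0$ in $\CH_0(X)$. If $X$ is uniruled, this holds for every $P$, and the ideal of every smooth point is generated by $d$ elements.
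\end{enumerate}
\end{corollary}

Part (a) is the singular Bloch conjecture \cite[Conj.~1.2]{Kr} for these varieties.

The closest earlier work is as follows. Krishna \cite{Kr} used the results of Cortiñas, Haesemeyer and Weibel to embed $\LW(X)$ in $KH_0(X)$ up to torsion, for isolated singularities and under cohomological hypotheses. We start from the same results. The relation of Du Bois singularities to homotopy invariance in $K$-theory and motivic cohomology is studied by Shen \cite{Sh} and by Burke--Popa--Shen \cite{BPS}, and Lemma \ref{dubois} is an estimate of the kind used there. The paper \cite{BPS} also applies the minimal model program to the weight two motivic cohomology of isolated klt singularities. Our induction in section \ref{sec:klt} is modelled on the proof of the extension theorem for differential forms by Greb--Kebekus--Kovács--Peternell \cite{GKKP}. Condition (ii) is proved in \cite{GKKP} for log canonical varieties, and by Park \cite{Pa} for normal Du Bois varieties.

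\section{Differential forms in top degree}\label{sec:forms}
In this section and the next, $X$ is as in Theorem \ref{main}. Differentials are taken over $\CC$ unless otherwise indicated. For a scheme $T$ of finite type, let $L^j_T$ be the $j$-th derived exterior power of the cotangent complex, and let $\DB^j_T$ be the $j$-th Du Bois complex. Its hypercohomology is $H^*_\cdh(T,\Omega^j)$ \cite{HJ}. If $\dim T\le n$, then the cohomology groups of $L_T^j$ and of $\DB^j_T$ vanish above degree $n$, and the map
\begin{equation}\label{top}
H^n(T,L^j_T)=H^n(T,\Omega^j_T)\longrightarrow H^n_\cdh(T,\Omega^j)
\end{equation}
is surjective \cite[Prop.~2.6]{CHW1}.

Write $Z_r$ and $E_r$ for the $r$-th infinitesimal thickenings of $Z$ in $X$ and of $E$ in $Y$. We need two theorems of Morrow.
\begin{itemize}
\item \emph{Pro cdh descent} \cite[\S2]{Mo2}: pullback is an isomorphism of pro systems of relative cohomology groups $\{H^i(X,Z_r;L^j)\}_r\to\{H^i(Y,E_r;L^j)\}_r$.
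\item \emph{The pro Hochschild--Kostant--Rosenberg theorem} \cite[Thm.~2.1]{Mo1}: for an ideal $I$ of a smooth $\CC$-algebra $R$, one has $\{\Omega^n_{R/I^r}\}_r\cong\{HH_n(R/I^r)\}_r$. By the Hodge decomposition of Hochschild homology, this says that $\{H_i(L^j_{R/I^r})\}_r=0$ for $i>0$.
\end{itemize}

\begin{proposition}\label{forms}
For $0\le j\le d$, the dual of $H^d(X,\Omega^j_X)\to H^d_\cdh(X,\Omega^j)$ is the inclusion
\[H^0(X,\omega_X^{d-j})\cap H^0(Y,\Omega_Y^{d-j}(\log E))\subseteq H^0(X,\omega_X^{d-j}).\]
In particular, conditions (ii) and (iii) of Theorem \ref{main} are equivalent.
\end{proposition}
\begin{proof}
Put $A_r=\Omega_Y^j(\log E)(-rE)$. Then $A_{r+1}\subseteq\ker(\Omega^j_Y\to\Omega^j_{E_r})\subseteq A_r$, so the two theorems above identify $\{H^d(X,Z_r;L^j)\}_r$ with $\{H^d(Y,A_r)\}_r$. On the other hand $\DB^j_E=\Omega^j_Y/A_1$, so cdh descent identifies $H^d_\cdh(X,Z;\Omega^j)$ with $H^d(Y,A_1)$. We obtain a commutative diagram with exact rows:
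\[\xymatrix@R=7mm{
\{H^{d-1}(Z_r,\Omega^j_{Z_r})\}_r\ar[r]\ar[d]&\{H^d(Y,A_r)\}_r\ar[r]^-b\ar[d]^c&H^d(X,\Omega_X^j)\ar[r]\ar[d]&0\\
H^{d-1}_\cdh(Z,\Omega^j)\ar[r]&H^d(Y,A_1)\ar[r]&H^d_\cdh(X,\Omega^j)\ar[r]&0.}\]
The left vertical arrow is surjective by (\ref{top}), so the right square is a pushout. All the vector spaces are finite dimensional, so the dual square is a pullback.

By Serre duality, the dual of $\{H^d(Y,A_r)\}_r$ is
\[\varinjlim_rH^0\bigl(Y,\Omega_Y^{d-j}(\log E)((r-1)E)\bigr)=H^0(U,\Omega_U^{d-j}),\]
and the dual of $c$ is the inclusion of the logarithmic forms. The dual of $H^d(X,\Omega_X^j)$ is $H^0(X,\omega_X^{d-j})$, and the dual of $b$ is restriction to $U$. Indeed, $b$ is compatible with the maps from the local cohomology groups $H^d_x(U,\Omega_U^j)$, $x\in U$, and a form on $U$ is determined by its residue pairings with these groups.
\end{proof}

\begin{lemma}\label{dubois}
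If $X$ has Du Bois singularities, then condition (iii) holds.
\end{lemma}
\begin{proof}
Let $\mathcal C^j$ be the cone of $L_X^j\to\DB^j_X$. In view of (\ref{top}), it suffices to show that $H^{d-1}(X,\mathcal C^j)=0$. The cohomology sheaves of $\mathcal C^j$ are coherent and supported on $Z$, so those in negative degrees do not contribute. It remains to prove that
\begin{equation}\label{support}
\dim\operatorname{Supp}\mathcal H^q(\mathcal C^j)\le d-q-2\qquad(q\ge0).
\end{equation}

Let $q=0$. Since $X$ is seminormal, outside a subset of codimension two it is étale locally the product of a smooth variety with the union of the coordinate axes in an affine space. There a section of $\mathcal H^0\DB^j_X$ is a collection of forms on the branches which agree on their intersection. Such a collection comes from a Kähler form, which gives (\ref{support}).

Let $q\ge1$, so that $\mathcal H^q(\mathcal C^j)=\mathcal H^q\DB_X^j$. For a Du Bois variety this sheaf is zero if $q\ge d-1$, by vanishing theorems of Steenbrink and Popa--Shen--Vo; see \cite[Prop.~3.2]{Sh}. If $q<d-1$, we use induction on $d$. A general hyperplane section $H$ is Du Bois, and there is an exact triangle \cite[Lem.~3.2]{SVV}
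\[\DB^{j-1}_H(-H)\longrightarrow\DB^j_X\otimes^L\mathcal O_H\longrightarrow\DB^j_H.\]
As $H$ is general, the middle term has cohomology sheaves $(\mathcal H^q\DB^j_X)|_H$. Their supports have dimension at most $d-q-3$ by induction, and (\ref{support}) follows.
\end{proof}

\section{The question of Binda and Krishna: proof of Theorem \ref{main}}\label{sec:main}
We use the following properties of motivic cohomology \cite{VSF}. The groups with compact support $H^i_c(T,\ZZ(n))$ equal $H^i(T,\ZZ(n))$ for proper $T$, have localization sequences, and satisfy
\begin{equation}\label{vanish}
H^i_c(T,\ZZ(n))=0\qquad\text{for }i>n+\dim T.
\end{equation}
If $V$ is smooth of pure dimension $n$, then duality in Voevodsky's category gives
\begin{equation}\label{duality}
H_c^{2n+i}(V,\ZZ(n+j))=\operatorname{Hom}(\ZZ,M(V)(j)[i]).
\end{equation}
In particular $H^{2n}_c(V,\ZZ(n))$ is the Suslin homology $H_0^S(V)$, and $\lambda_X$ is induced by the maps $Z_0(U)\to H_0^S(U)\to H^{2d}(X,\ZZ(d))$.

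\begin{lemma}\label{generators}
Let $T$ be projective, and let $V\subseteq T$ be a smooth open subset of pure dimension $n$, possibly empty, with $\dim(T\setminus V)<n$. Then $H^{2n}(T,\ZZ(n))$ is generated by the classes $[x]$ of points $x\in V$. The group $H^{2n+1}(T,\ZZ(n+1))$ is generated by the products $[x]\cdot a$ with $x\in V$ and $a\in\CC^\times$.
\end{lemma}
\begin{proof}
By (\ref{vanish}) the two groups are quotients of the corresponding groups with compact support of $V$. By (\ref{duality}) these are $H_0^S(V)$ and a direct summand of $H_0^S(V\times\mathbb G_m)$, and the point $(x,a)$ projects to $[x]\cdot a$.
\end{proof}

Thus $\lambda_X$ is always surjective. We first show that its injectivity restricts the poles of regular forms. The invariant of zero-cycles used in the proof goes back to Mumford, and in this form to Srinivas \cite{Sr}.

\begin{proof}[Proof that (i) implies (ii)]
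Let $\omega\in H^0(X,\omega^p_X)$. Choose a countable, algebraically closed subfield $k\subset\CC$ over which $X$, $\pi$ and $\omega$ are defined. A closed point $x\in U$ gives a morphism from $\operatorname{Spec}\CC$ to the $k$-model of $U$, and hence a form $x^*\omega\in\Omega^p_{\CC/k}$. We claim that $x\mapsto x^*\omega$ defines a homomorphism
\[e_\omega:\LW(X)\longrightarrow\Omega^p_{\CC/k}.\]
The $k$-model splits $\Omega^d_{X/k}$ as $\bigoplus_i\Omega^i_{\CC/k}\otimes_\CC\Omega^{d-i}_X$. Consider the composite
\[\LW(X)\to K_0(X)\xrightarrow{ch_d}H^d(X,\Omega^d_{X/k})\to\Omega^p_{\CC/k}\otimes_\CC H^d(X,\Omega_X^{d-p})\xrightarrow{1\otimes\omega}\Omega^p_{\CC/k}.\]
Let $u_1,\dots,u_d$ be étale coordinates near $x$, defined over $k$, and put $a_i=u_i(x)$. Then $ch_d(\mathcal O_x)$ is, up to a universal sign, the image of the local class $\bigwedge_i(du_i-da_i)/\prod_i(u_i-a_i)$. Expanding and taking the residue shows that the composite sends $x$ to $x^*\omega$, up to a sign depending only on $d$ and $p$. This proves the claim.

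Suppose that $\omega$, as a section of $\Omega^p_Y(\log E)$, has a pole of order $m\ge1$ along a component $E_1$ of $E$. Choose coordinates $t,u_2,\dots,u_d$ over $k$ at the generic point of $E_1=\{t=0\}$, and write
\[\omega=t^{-m}(\alpha+\beta\wedge d\log t).\]
Here $\alpha$ and $\beta$ have no poles, involve only the $du_i$, and do not both vanish on $E_1$. Let $y\in E_1(\CC)$ be generic over $k$. Then $y^*\alpha$ and $y^*\beta$ are not both zero.

Let $C\subseteq Y$ be a smooth projective curve meeting $E_1$ transversally at $y$. Given $a\in\CC^\times$, choose $f\in\CC(C)^\times$ with $f\equiv1+at^m$ modulo $t^{m+1}$ at $y$, and with $f\equiv1$ to high order at the other points of $C\cap E$. Then $\operatorname{div}f$ vanishes in $H^S_0(U)$. By (i) it vanishes in $\LW(X)$, so $e_\omega(\operatorname{div}f)=0$.

Now apply the residue theorem to the image of $\omega\wedge d\log f$ under the natural map
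\[\Omega^{p+1}_{\CC(C)/k}\longrightarrow\Omega^p_{\CC/k}\otimes_\CC\Omega^1_{\CC(C)/\CC}.\]
At $x\in C\cap U$ the residue is $\operatorname{ord}_x(f)\,x^*\omega$, and these residues add up to $e_\omega(\operatorname{div}f)=0$. There is no residue at the points of $C\cap E$ other than $y$. At $y$ the leading term of $d\log f$ is $t^m(da+ma\,d\log t)$. Hence
\[ma\,y^*\alpha-y^*\beta\wedge da=0.\]
Taking $a=1$ gives $y^*\alpha=0$. Taking $a$ transcendental over $k(y)$ then gives $y^*\beta=0$, a contradiction.
\end{proof}

For the converse, let $k$ be $\QQ$ or $\CC$, let $L\Omega^{<m}$ be the derived de Rham complex modulo the $m$-th step of its Hodge filtration, and put
\[F^m_k=\operatorname{Cone}\bigl(R\Gamma(X,L\Omega^{<m}_{X/k})\to R\Gamma_\cdh(X,\Omega^{<m}_{/k})\bigr).\]
The Chern character identifies the fibre of $K(X)\to KH(X)$ with the cofibre of the map from the cyclic homology of $X$ over $\QQ$ to its cdh version \cite[Thm.~1.6]{CHW1}. It respects the Adams decompositions \cite{CHW2}. In weight $d$ this gives an exact sequence
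\begin{equation}\label{chw}
H^{2d-2}(F^d_\QQ)\longrightarrow K_0(X)_\QQ^{(d)}\longrightarrow KH_0(X)_\QQ^{(d)}=H^{2d}(X,\QQ(d));
\end{equation}
see also \cite[\S4]{EM}.

\begin{lemma}\label{nil}
If (iii) holds, then $H^{2d-2}(F^d_\QQ)=0$.
\end{lemma}
\begin{proof}
Filter the de Rham complexes by the number of differentials coming from $\CC$, as in the construction of the Gauss--Manin connection. This gives a finite filtration of $F^d_\QQ$ with graded pieces $\Omega^{d-m}_{\CC/\QQ}\otimes_\CC F^m_\CC[m-d]$, for $1\le m\le d$. So it suffices to prove that $H^{d+m-2}(F^m_\CC)=0$. Writing
\[\rho^n:H^n(X,L\Omega_X^{<m})\longrightarrow H^n_\cdh(X,\Omega^{<m}),\]
we must show that $\rho^{d+m-2}$ is surjective and that $\rho^{d+m-1}$ is injective.

Every $\rho^n$ is surjective, by an argument familiar from the theory of Du Bois singularities. The Hodge-completed derived de Rham cohomology of $X$ maps isomorphically to $H^n_\cdh(X,\Omega^\bullet)=H^n(X(\CC),\CC)$ \cite[\S\S4--5]{Bh}. Since $X$ is projective, the Hodge spectral sequence degenerates \cite{DB}, so this group surjects onto $H^n_\cdh(X,\Omega^{<m})$. The composite factors through $\rho^n$.

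Next, $d+m-1$ is the top degree in which the two truncated complexes can have cohomology. The source and target of $\rho^{d+m-1}$ are therefore the cokernels of the de Rham differential $H^d(X,\Omega^{m-2})\to H^d(X,\Omega^{m-1})$, formed in the Zariski and cdh topologies respectively. So $\rho^{d+m-1}$ is bijective by (iii).
\end{proof}

\begin{proof}[Proof that (iii) implies (i)]
Let $N=\ker\lambda_X$. The kernel of $\LW(X)\to K_0(X)$ is killed by $(d-1)!$, by a theorem of Levine \cite{Le2}. The class of a smooth point $x$ has Adams weight $d$, and its image in $H^{2d}(X,\QQ(d))$ is $\lambda_X(x)$; both statements can be checked with supports in $x$. Hence $N$ is torsion, by (\ref{chw}) and Lemma \ref{nil}.

By Biswas--Srinivas \cite{BS}, the Abel--Jacobi map $\mathrm{AJ}$ from the degree zero part of $\LW(X)$ to the semi-abelian variety $J^d(X)$ is injective on torsion. It therefore remains to show that $\mathrm{AJ}(N)=0$.

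We claim that $N$ is generated by differences $W_a-W_b$ of the following kind. Here $W$ is a finite correspondence from a dense open subset $T\subseteq\mathbb A^1$ to $U$, whose fibres $W_a$, $a\in T(\CC)$, all have the same image under $\lambda_X$. The relations defining $H_0^S(U)$ are of this kind. The remaining relations are given by the exact sequence
\[H^{2d-1}(Z,\ZZ(d))\xrightarrow{\ \partial\ }H_0^S(U)\longrightarrow H^{2d}(X,\ZZ(d)).\]
By Lemma \ref{generators}, the image of $\partial$ is generated by elements $\partial[z]\cdot a$ with $z\in Z$ and $a\in\CC^\times$. By (\ref{duality}), the class $\partial[z]\in H_c^{2d-1}(U,\ZZ(d-1))$ is a morphism $\ZZ(1)[1]\to M(U)$. Its composite with $M(\mathbb G_m)\to\ZZ(1)[1]$ is represented on some dense open subset $T\subseteq\mathbb G_m$ by a finite correspondence $W$. Thus $W_a=\partial[z]\cdot a$ in $H_0^S(U)$ for $a\in T(\CC)$. Every element of $\CC^\times$ is a quotient $a/b$ with $a,b\in T(\CC)$, so the claim follows.

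For any such $W$ and fixed $b$, the map $a\mapsto\mathrm{AJ}(W_a-W_b)$ is continuous on the connected space $T(\CC)$. It takes values in the torsion subgroup of $J^d(X)$, which is countable. So it is constant, and hence zero.
\end{proof}

Together with Proposition \ref{forms} and Lemma \ref{dubois}, this proves Theorem \ref{main}.

\section{Log terminal singularities: proof of Theorem \ref{klt}}\label{sec:klt}
For an irreducible projective variety $T$ of dimension $n$, put $h(T)=H^{2n}(T,\QQ(n))$. By Lemma \ref{generators}, it is spanned by the points of any dense smooth open subset. Call a birational map $T\dashrightarrow T'$ an \emph{$h$-equivalence} if the identification of such open subsets induces an isomorphism $h(T)\cong h(T')$. Birational maps of smooth projective varieties are $h$-equivalences, since then $h=\CH_0\otimes\QQ$. Maps which are isomorphisms in codimension one are also $h$-equivalences, by (\ref{vanish}).

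\begin{proposition}\label{mmp}
If $X$ is projective and of klt type, then every projective resolution of $X$ is an $h$-equivalence.
\end{proposition}
\begin{proof}
We use induction on $d$, the case $d\le1$ being trivial. Let $(X,\Delta)$ be klt. It suffices to treat one log resolution $\mu:T_0\to X$ of this pair. Let $\Gamma$ be the sum of $\mu_*^{-1}\Delta$ and of all the exceptional prime divisors. Then
\[K_{T_0}+\Gamma=\mu^*(K_X+\Delta)+G,\]
where $G$ is exceptional and has positive coefficient along every exceptional prime divisor. For small rational $\epsilon>0$ the pair $(T_0,\Gamma-\epsilon G)$ is klt, and its log canonical divisor is numerically equivalent over $X$ to $(1-\epsilon)(K_{T_0}+\Gamma)$. By \cite[Cor.~1.4.2]{BCHM}, there is therefore a terminating $(K_{T_0}+\Gamma)$-minimal model program over $X$. All its pairs are $\QQ$-factorial and dlt \cite[Cor.~3.44]{KM}. By the negativity lemma it contracts all of $G$, so its last model is isomorphic to $X$ in codimension one.

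Flips are isomorphisms in codimension one. It remains to treat a divisorial contraction $g:T\to T'$ of the program. Its exceptional locus is a prime divisor $D$, which has coefficient one in the transform $\Gamma_T$ of $\Gamma$. Put $B=g(D)$ and $s=\dim B\le d-2$. By (\ref{vanish}) we have $h(T')=H^{2d}_c(T\setminus D,\QQ(d))$, and there is an exact sequence
\[H^{2d-1}(T,\QQ(d))\longrightarrow H^{2d-1}(D,\QQ(d))\longrightarrow h(T')\longrightarrow h(T)\longrightarrow0.\]
The second term is spanned by $h(D)\cdot\CC^\times$, by Lemma \ref{generators}. So it is enough to prove that the restriction map
\begin{equation}\label{restriction}
H^{2d-2}(T,\QQ(d-1))\longrightarrow h(D)
\end{equation}
is surjective.

We first find generators of $h(D)$. For small rational $\delta>0$, the pair $(T,D+(1-\delta)(\Gamma_T-D))$ is plt, and its log canonical divisor is anti-ample over $T'$. Hence $D$ is normal \cite[Prop.~5.51]{KM}, and adjunction \cite[Thm.~4.9]{Ko} gives a klt pair $(D,\Delta_D)$ with $-(K_D+\Delta_D)$ ample over $B$. By induction, $h(D)=\CH_0(\widetilde D)_\QQ$, where $\widetilde D\to D$ is a resolution which is an isomorphism over $D_\reg$.

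The fibres of $D\to B$ are fibres of $g$, so they are connected. The fibre $F$ over a general point $b\in B$ is thus a klt log Fano variety of dimension $d-1-s\ge1$. It is rationally connected \cite{Zh,HM}, and so is its resolution, the fibre of $\widetilde D$ over $b$. All points of $F\cap D_\reg$ therefore have the same class $\xi_b\in h(D)$. These classes span $h(D)$, by Lemma \ref{generators}.

We now lift $\xi_b$. Since $b$ is general, it is a smooth point of $B$, the map $D_\reg\to B$ is smooth along $F\cap D_\reg$, and $F\setminus D_\reg$ has codimension at least two in $F$. Choose a neighbourhood $V$ of $b$ in $T'$ and functions $t_1,\dots,t_s$ on $V$ which generate the ideal of $b$ in $B\cap V$. Let $H_1,\dots,H_{d-2-s}$ be general very ample divisors on $T$. Then
\[C=F\cap H_1\cap\dots\cap H_{d-2-s}\]
is a smooth projective curve contained in $D_\reg$. In $D\cap g^{-1}V$ it is the transversal intersection of the $d-2$ Cartier divisors $\{g^*t_i=0\}$ and $H_l$.

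Choose $e>0$ such that $eD$ is Cartier. An effective Cartier divisor has a class in $H^2(-,\ZZ(1))$ with supports in that divisor. Multiplying the classes of $eD$ and of the $d-2$ divisors above, we obtain
\[\gamma\in H^{2d-2}_C(g^{-1}V,\QQ(d-1))=H^{2d-2}_C(T,\QQ(d-1)).\]
The equality is excision, which applies because $C$ is closed in $T$. On $D$, the first factor of $\gamma$ becomes $c_1(\mathcal O(eD)|_D)$, and the product of the others is the fundamental class of $C$ in $D_\reg$. So the image of $\gamma$ under (\ref{restriction}) is represented by a divisor of $\mathcal O(eD)|_C$, and equals $e(D\cdot C)\,\xi_b$. Since $-D$ is $g$-ample, $D\cdot C\ne0$. Hence (\ref{restriction}) is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{klt}]
Both maps are surjective, so we must show that their composite is injective.

Suppose first that $X$ is projective. Singularities of klt type are rational, hence Du Bois \cite[Ch.~6]{Ko}. Theorem \ref{main} and Proposition \ref{mmp} therefore give $\LW(X)_\QQ\cong\CH_0(Y)_\QQ$. The fibres of $\pi$ are rationally chain connected \cite{HM}, and every curve in $X$ is dominated by a curve in $Y$. It follows that $\CH_0(Y)_\QQ\cong\CH_0(X)_\QQ$. So the kernel of $\LW(X)\to\CH_0(X)$ is torsion.

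The Albanese morphism of $Y$ contracts the fibres of $\pi$, so it factors through the normal variety $X$. The Albanese map on the degree zero part of $\LW(X)$ thus factors through $\CH_0(X)$. This map is injective on torsion, by Roitman's theorem for normal projective varieties \cite{Le1,KS}. So the kernel is zero.

Now let $X$ be quasi-projective, with $(X,\Delta)$ klt. Choose a normal projective compactification $X'$ such that $X'\setminus X$ is the support of an effective Cartier divisor. Let $Y'\to X'$ be a log resolution of $X'$ and of the closure of $\Delta$. Let $\Gamma$ be the strict transform of $\Delta$ plus $1-\epsilon$ times the reduced exceptional divisor. For small rational $\epsilon>0$, the divisor $K_{Y'}+\Gamma$ exceeds the pullback of $K_X+\Delta$, over $X$, by an effective exceptional divisor. The log canonical model $\overline X$ of $(Y',\Gamma)$ over $X'$ exists by \cite[Thm.~1.2]{BCHM}, and $\overline X\to X'$ is then an isomorphism over $X$. Thus $\overline X$ is a projective compactification of klt type, whose boundary $\overline X\setminus X$ has pure codimension one.

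Let $z\in Z_0(U)$ vanish in $\CH_0(X)$. In $\CH_0(\overline X)$ it equals a cycle $z'$ on the boundary. Each component of the boundary meets $\overline X_\reg$. Moving $z'$ on resolutions of these components, we may assume that it is supported in $\overline X_\reg\setminus X$. By the projective case, $z=z'$ in $\LW(\overline X)$. Restricting to $X$ gives $z=0$ in $\LW(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a) we have $\CH_0(Y)=\ZZ$. For (b) we use two theorems of Murthy \cite[\S3]{Mu}, valid for normal affine complex varieties of dimension $d\ge2$. First, $P$ has a free summand of rank one if and only if the zero scheme of a general section has trivial class in $K_0(A)$. Second, the ideal of a smooth point with trivial class in $K_0(A)$ is generated by $d$ elements.

The zero scheme of a general section is a finite set of smooth points representing $c_d(P)\cap[X]$. If this class vanishes, then the zero scheme is trivial in $\LW(X)$ by Theorem \ref{klt}, hence in $K_0(A)$. The converse is clear. Finally, if $X$ is uniruled, then every smooth point lies on an affine rational curve closed in $X$. So $\LW(X)=\CH_0(X)=0$.
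\end{proof}

Two comments on the hypothesis of Theorem \ref{klt} are in order. It cannot be weakened to log canonical. A quartic surface whose only singularity is an ordinary triple point is log canonical and rational, so $\CH_0(Y)=\ZZ$. But it carries a nonzero regular $2$-form $\omega$, and $e_\omega$ vanishes at the $k$-rational points and not at the $k$-generic ones.

We do not prove Theorem \ref{klt} for arbitrary rational singularities, although Theorem \ref{main} applies to them. There is a conditional statement for a projective threefold $X$ with isolated rational singularities. Assuming Bloch's conjecture for surfaces, a proof of which is announced in \cite{OA}, Burke--Popa--Shen \cite{BPS} show that $H^5(X,\QQ(2))=0$. Then $H^4(Y,\QQ(2))$ surjects onto $H^4(E,\QQ(2))$, so Lemma \ref{generators} and localization give $h(X)\cong h(Y)$. Theorem \ref{main} and Roitman's theorem now yield $\LW(X)\cong\CH_0(Y)$.

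\end{document}
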